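# The rank-one theorem in metric measure spaces: the critical dimension is three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Alberti's rank-one theorem for the Cantor part of BV maps on every complete doubling metric measure space that supports a 1-Poincaré inequality and has dimension less than 3. The threshold is sharp. The theorem fails in such a space of dimension exactly 3, and in an Ahlfors $Q$-regular one for every $Q>3$.

## 1. Introduction

A *PI space* is a complete metric space $(X,d)$ with a doubling measure $\mu$ supporting a weak 1-Poincaré inequality. Its *dimension* is the infimum of the exponents $Q$ for which there is a constant $C$ with
$$\mu(B(x,R))\le C(R/r)^Q\mu(B(x,r))\qquad(x\in X,\ 0<r\le R).\tag{1.1}$$
An Ahlfors $Q$-regular space has dimension $Q$.

The variation measure $\|Du\|$ is defined by relaxing $\int\operatorname{lip}u\,d\mu$ in $L^1_{\rm loc}$ [17]. This agrees with the definitions based on curves [2]. For $f\in BV(\Omega;\mathbb R^k)$, with $\Omega\subset X$ open, put $\nu=\sum_i\|Df_i\|$. At $\nu$-almost every $x$, the densities
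$$N_x(a)=\frac{d\|D(a\cdot f)\|}{d\nu}(x),\qquad a\in\mathbb Q^k,$$
extend to a nonzero seminorm on $\mathbb R^k$. The *rank of $Df$ at $x$* is $k-\dim\ker N_x$. It is invariant under bi-Lipschitz changes of metric. In Euclidean spaces, Carnot groups and RCD spaces it is the rank of the polar matrix of $Df$.

The *Cantor part* $\nu^c$ is the restriction of the singular part of $\nu$ to the Lebesgue points of $f$. We say that $X$ has the *rank-one property* if $Df$ has rank one $\nu^c$-almost everywhere, for every such $f$. Jumps must be excluded for a trivial reason: glue three half-planes along a line, and let $f$ take three non-collinear values on them.

### Previous results

Alberti [1] proved the rank-one theorem in $\mathbb R^n$. Other proofs are due to De Philippis–Rindler [8] and Massaccesi–Vittone [16]. Antonelli–Brena–Pasqualetto [3] extended it to $\mathrm{RCD}(K,N)$ spaces. Don–Massaccesi–Vittone [10] proved it in a class of Carnot groups, and De Philippis–Gervani–Massaccesi–Vittone [7] recently proved it in all Carnot groups. Each of these results uses a rigid infinitesimal structure.

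Lahti [15] asked whether the theorem has a counterpart in metric measure spaces. He proved that bounded injective BV maps between Ahlfors $Q$-regular spaces behave non-quasiconformally at almost every point of the singular part, and deduced the Euclidean theorem. His result gives no bound on the rank in a metric space. To my knowledge, the rank-one property has been neither proved nor disproved for PI spaces, even Ahlfors 2-regular ones.

### New results

**Theorem A.** *Every PI space satisfying (1.1) for some $Q<3$ has the rank-one property.*

Let $\mathbb T=\mathbb R/\mathbb Z$ and $N_i=2^{4^i}$, and define
$$W(x)=\sum_{i\ge1}2^{-i}\sin(2\pi N_ix),\qquad Z_1=\partial_x,\qquad Z_2=\partial_y+W(x)\partial_z .$$

**Theorem B.** *Each of the following compact PI spaces carries a continuous $f\in BV(X;\mathbb R^2)$ such that $\nu^c\ne0$ and $Df$ has rank two $\nu^c$-almost everywhere.*

1. *The torus $\mathbb T^3$, with Lebesgue measure and the control distance of $Z_1,Z_2$. Its small balls have measure comparable to $r^3/\sqrt{\log(1/r)}$.*
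2. *For every $Q>3$, a suitable Ahlfors $Q$-regular space.*

**Corollary.** *Let $s\ge1$. All PI spaces of dimension $s$ have the rank-one property if and only if $s<3$.*

Among Ahlfors regular spaces, only the exponent $Q=3$ is left undecided.

### Method and conventions

The proof of Theorem A develops Lahti's idea that full rank forces quasiconformal behaviour, and hence higher integrability. A rank-two Cantor part yields two vector fields along which $f$ is almost conformal (§3). A stabilization argument in the spirit of Cheeger [5] gives a chart $\pi:X\to\mathbb R^2$ adapted to these fields (§4). When $Q<3$, this chart is Lipschitz light, in the sense of [6], at all relevant scales (§5). This leads to an estimate of Dorronsoro type [11] (§6). The Jacobian is then almost a null Lagrangian, and the resulting $L^2$ bound contradicts singularity (§7). The planar case of Alberti's theorem is used once, in Lemma 5.1.

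We write $\operatorname{avg}_Bg$ or $g_B$ for the mean of $g$ over $B$, and $\approx$ for comparability. Standard facts about PI spaces are in [12].

## 2. Proof of Theorem B

### 2.1. The function $W$

Put $\omega(r)=(\log(1/r))^{-1/2}$. Every interval $I$ of small length $r$ satisfies
$$\operatorname{osc}_IW\le C\omega(r),\qquad \inf_{a\in\mathbb R}\operatorname{avg}_I|W-a|\ge c\,\omega(r).\tag{2.1}$$
Indeed, choose $i$ with $N_i^{-1}\le r<N_{i-1}^{-1}$, so that $\omega(r)\approx2^{-i}$. For the upper bound, estimate the terms of index less than $i$ by their Lipschitz constants and the others by their amplitudes.

For the lower bound, integrate $W-a$ against $\sin(2\pi N_{i+1}x)$ over a subinterval $I'$ made of whole periods, with $|I'|\ge r/2$. The term of index $i+1$ contributes $2^{-i-2}|I'|$. Later terms contribute zero, and earlier terms contribute $O(N_i/N_{i+1})|I'|$.

### 2.2. The spaces

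We use a variant of Laakso's construction [14] to adjust the volume growth. Let $(q_n)_{n\ge1}$ be a bounded sequence of positive integers. Give $K=\prod_n\{1,\dots,q_n\}$ the uniform product measure and the metric $\sum_n2^{-n}1_{k_n\ne k_n'}$.

Say that $x\in\mathbb T$ has *level $n$* if it is an odd multiple of $2^{-n}$. In $\mathbb T\times K$, identify $(x,k)$ with $(x,k')$ when $x$ has level $n$ and $k,k'$ differ only in coordinate $n$. Let $\mathbb L$ be the quotient, with the quotient of the sum metric and the image $m$ of the product measure.

Fix $(x,k)$ and $n\ge2$. The interval $I=(x-2^{-n},x+2^{-n})$ contains at most two points of level at most $n$. Call an index $l$ *free* if $I$ contains a point of level $l$. In particular, all $l>n$ are free. Consider the cell
$$I\times\{k':k'_l=k_l\text{ whenever $l$ is not free}\}.$$
Its image contains the ball of radius $2^{-n}$ about $(x,k)$ and has diameter at most $C2^{-n}$. Hence balls of radius $2^{-n}$ have measure $\approx2^{-n}/(q_1\cdots q_n)$.

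Let $g$ be Lipschitz on $\mathbb L$ and let $l$ be free. Every point of $I$ is within $C\min(2^{-l},2^{-n})$ of a point of $I$ of level $l$, where $g$ does not depend on $k_l$. So averaging over $k_l$ changes $g$, in $L^1$ of the cell, by at most
$$C\min(2^{-l},2^{-n})\int_{\rm cell}\operatorname{lip}g\,dm .$$
These averaging operators are commuting $L^1$ contractions. Sum over the free indices and then use the Poincaré inequality on $I$. This shows that $\mathbb L$ is a PI space. Here and below, testing Lipschitz functions suffices by Keith's theorem; see [12].

Regard $W$ as a function on $\mathbb L$, and let $X=\mathbb L\times\mathbb T^2$ and $\mu=m\otimes\mathcal L^2$. The distance on $X$ is the infimal cost of a finite chain of the following moves:

- $(p,y,z)\to(p',y,z)$, at cost $d_{\mathbb L}(p,p')$;
- $(p,y,z)\to(p,y+t,z+tW(p))$, at cost $|t|$.

When all $q_n=1$, this is the control distance on $\mathbb T^3$ meant in Theorem B.

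**Lemma 2.1.** *$X$ is a compact PI space. For small $r$, a ball of radius $r$ centred over $p_0\in\mathbb L$ has measure $\approx m(B(p_0,r))\,r^2\omega(r)$.*

*Proof.* Let $B=B(p_0,r)$. By translation invariance, take the centre to be $(p_0,0,0)$. Use the coordinates $y$ and $\zeta=(z-W(p_0)y)/\omega(r)$. The second move becomes translation by $t(1,V(p))$, where $V=(W-W(p_0))/\omega(r)$.

By (2.1) and the description of the cells, $|V|\le C$ on $B$ and $\operatorname{avg}_B|V-V_B|\ge c$. So there are sets $B_1,B_2\subset B$, each of measure at least $c\,m(B)$, with $V(p_1)-V(p_2)\ge c$ for $p_i\in B_i$. For such points, every $e\in\mathbb R^2$ can be written as
$$e=t_1(1,V(p_1))+t_2(1,V(p_2)),\qquad|t_i|\le C|e|.\tag{2.2}$$
The ball of radius $r$ lies in the box $B\times S$, where $S=\{|y|,|\zeta|\le Cr\}$. By (2.2), this box has diameter at most $C'r$. This gives the volume estimate, doubling and compactness.

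Let $g$ be Lipschitz and put $\bar g(y,\zeta)=\operatorname{avg}_Bg(\cdot,y,\zeta)$. Let $S'$ be a large fixed dilate of $S$, and put
$$\Gamma=m(B)^{-1}\int_{CB\times S'}\operatorname{lip}g .$$
The Poincaré inequality on $\mathbb L$ gives $\int_{B\times S'}|g-\bar g|\le Cr\,m(B)\Gamma$. By Chebyshev's inequality there are $p_i\in B_i$ with
$$\int_{S'}\big(|g(p_i,\cdot)-\bar g|+r\,(\operatorname{lip}g)(p_i,\cdot)\big)\le Cr\Gamma .$$
Integrating along the two directions in (2.2) gives $\int_S|\bar g(\cdot+e)-\bar g|\le Cr\Gamma$ for all $e\in S-S$. Averaging over $e$ proves the Poincaré inequality at small scales. Large scales follow from compactness and connectedness. ∎

For part 1 of Theorem B take all $q_n=1$. For part 2 choose bounded $q_n$ with $q_1\cdots q_n\approx2^{n(Q-3)}n^{-1/2}$. This is possible because the right side is eventually increasing, with bounded successive ratios. By Lemma 2.1, $X$ is then Ahlfors $Q$-regular.

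### 2.3. The map

Write $\nabla_Z\phi=(Z_i\phi_k)_{i,k}$.

**Lemma 2.2.** *There are $\phi_i\in C^1(\mathbb T^3;\mathbb R^2)$ and continuous functions $s_i$ with $|s_i|\le2$ such that*
$$\|\phi_i\|_\infty+\|\nabla_Z\phi_i-s_iI\|_\infty\to0,\qquad s_i\overset*\rightharpoonup0,\qquad s_i^2\overset*\rightharpoonup\tfrac18 .$$

*Proof.* Let $N=N_{i-1}$, so that $N_i=N^4$. Write $W=S+2^{-i}R$, where $S$ is the sum of the terms of index less than $i$. Then $\operatorname{Lip}S\le2\pi N$ and $|R|\le2$, and $R$ has a periodic primitive $P$ with $|P|\le N^{-4}$.

For $x\in[k/N^2,(k+1)/N^2)$, let $m_k$ be an integer nearest to $2^iN^3S(k/N^2)$, and put $\Theta=2\pi(2^iN^3z-m_ky)$. On each such slab,
$$Z_1\Theta=0,\qquad Z_2\Theta=2\pi N^3\big(R+O(2^i/N)\big).$$
With $\chi(x)=\sin^2(\pi N^2x)$, set
$$\phi_i=\Big(\chi P\cos\Theta,\ \frac{\chi\sin\Theta}{2\pi N^3}\Big),\qquad s_i=\chi R\cos\Theta .$$
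Since $\chi$ and $\chi'$ vanish on the boundaries of the slabs, $\phi_i$ is $C^1$. Differentiation gives $\nabla_Z\phi_i=s_iI+O(2^i/N)$.

For the weak limits, integrate first in $z$. The frequencies of $R$ are much larger than that of $\chi$, and the means of $\chi^2$, $R^2$ and $\cos^2\Theta$ are $\frac38$, $\frac23$ and $\frac12$. ∎

We now iterate, as in a Riesz product. Start with $f_0=0$ and $\lambda_0=1$. Given $f_n$ and a smooth $\lambda_n>0$, put $f_{n+1}=f_n+\frac14\lambda_n\phi_i$. Let $\lambda_{n+1}$ be a smooth positive uniform approximation of $\lambda_n(1+s_i/4)$. If $i$ is large and the approximation is close, then inductively:

1. $\|f_{n+1}-f_n\|_\infty+\|\nabla_Z(f_{n+1}-f_n)-(\lambda_{n+1}-\lambda_n)I\|_\infty\le2^{-n}$;
2. $\frac12<\int\lambda_{n+1}<2$ and $\int\sqrt{\lambda_{n+1}}\le(1-c)\int\sqrt{\lambda_n}$;
3. $\int\lambda_{n+1}/(1+\lambda_k)<\int\sqrt{\lambda_k}$ for all $k\le n+1$.

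For item 2, use $\sqrt{1+t}\le1+t/2-t^2/20$ for $|t|\le\frac12$. For $k=n+1$ in item 3, use $t/(1+t)\le\sqrt t/2$.

The maps $f_n$ converge uniformly to a continuous map $f$. A subsequence of $\lambda_n\mathcal L^3$ converges weakly to a nonzero measure $\lambda$. The functions $\psi_k=\lambda_k/(1+\lambda_k)$ satisfy
$$\int\psi_k\,d\mathcal L^3\to0,\qquad\int(1-\psi_k)\,d\lambda\to0,$$
so $\lambda\perp\mathcal L^3$. By item 1,
$$\nabla_Zf=I\lambda+F\mathcal L^3\tag{2.3}$$
in distributions, with $F$ continuous.

Lift $f$ to $X$. Let $\tilde\lambda$ be the image in $X$ of the product of $\lambda$ with the measure on $K$. Then $\tilde\lambda\perp\mu$.

For a $C^1$ function $\phi$ on $\mathbb T^3$ we have $\operatorname{lip}\phi\le|Z_1\phi|+|Z_2\phi|$ on $X$. Hence $\operatorname{lip}f_n\le C(\lambda_n+1)$. Conversely, a locally Lipschitz $g$ on an open subset of $X$ satisfies $|Z_ig|\le\operatorname{lip}g$ almost everywhere on each sheet $\mathbb T^3\times\{k\}$. Lower semicontinuity, Fatou's lemma and (2.3) therefore give
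$$\max(|a_1|,|a_2|)\,\tilde\lambda\le\|D(a\cdot f)\|\le C|a|(\tilde\lambda+\mu)\qquad(a\in\mathbb R^2).$$
Since $f$ is continuous, $\nu^c\approx\tilde\lambda$, and the rank is two $\nu^c$-almost everywhere. This proves Theorem B. ∎

## 3. Vector fields and a Harnack inequality

The rest of the paper proves Theorem A by contradiction. After a bi-Lipschitz change of metric, $X$ is geodesic. Since $Q<3$, every ball $B$ of radius $r$ satisfies the Sobolev–Poincaré inequality [12]
$$\big(\operatorname{avg}_B|g-g_B|^{3/2}\big)^{2/3}\le Cr\,\|Dg\|(B)/\mu(B).\tag{3.1}$$
Suppose the rank is at least two on a set of positive $\nu^c$-measure. Then the same is true for some pair of components. After multiplying by a cutoff, we may assume that $f=(u,v)\in BV(X;\mathbb R^2)$.

### 3.1. Vector fields

A *vector field* is a bounded derivation with bounded divergence. Thus $b$ acts linearly on locally Lipschitz functions, obeys the Leibniz and chain rules, and satisfies $|b\phi|\le\|b\|\operatorname{Lip}(\phi|_O)$ almost everywhere on each open set $O$.

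We use the following results of Di Marino [9]. For $g\in BV_{\rm loc}$ there is a measure $bg$ with $|bg|\le\|b\|\,\|Dg\|$ and
$$\int\phi\,d(bg)=-\int g\,(b\phi+\phi\operatorname{div}b)\,d\mu\tag{3.2}$$
for compactly supported Lipschitz $\phi$. Moreover, $\|Dg\|(X)=\sup_{\|b\|\le1}(bg)(X)$ for $g\in BV(X)$.

**Lemma 3.1.** *There is a pair $h=(h_1,h_2)$ of vector fields with the following property. Put $hf=(h_if_k)_{i,k}$ and*
$$\mathcal E=|hf-I\nu|+(\nu-\nu^c).$$
*Then for every $\varepsilon>0$ there is a compact set $Z$ with $\mathcal E(Z)<\varepsilon\nu(Z)$.*

*Proof.* Take a maximizing sequence of fields for each $a\cdot f$ with $a\in\mathbb Q^2$. For the resulting countable family,
$$N_x(a)=\sup_b\,a\cdot\frac{d(bf)}{d\nu}(x)\qquad\nu\text{-almost everywhere}.$$
So the vectors $d(bf)/d\nu$ span $\mathbb R^2$ at almost every point of rank two. Hence, for some pair $b_1,b_2$, the matrix $d(b_if_k)/d\nu$ has an invertible value in its $\nu^c$-essential range. Constant linear combinations of $b_1,b_2$ turn this value into $I$. Inner regularity gives $Z$. ∎

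We use the Lebesgue representative of $f$, extended by zero.

**Lemma 3.2.** *Let $\Phi$ be $C^1$ with bounded gradient, and let $\psi:X\to\mathbb R^l$ be Lipschitz. Then*
$$\|D\Phi(f)\|\le C|\nabla\Phi(f)|\,\nu+C\|\nabla\Phi\|_\infty\mathcal E,\tag{3.3}$$
$$\big|h_i\Phi(\psi,f)-(\nabla_\psi\Phi\cdot h_i\psi)\,\mu-(\partial_{f_i}\Phi)\,\nu\big|\le C\|\nabla\Phi\|_\infty\mathcal E.\tag{3.4}$$

*Proof.* Let $F$ be $f$ or $(\psi,f)$, and let $\nu_F$ be the sum of the variation measures of its components. Let $F_r=\sum_k\varphi_kF_{B_k}$ be its discrete convolution. Here the $B_k$ are balls of radius $r$ centred on a net, and $(\varphi_k)$ is a subordinate $C/r$-Lipschitz partition of unity.

By (3.1), $\operatorname{lip}F_r\le C\nu_F(CB_k)/\mu(B_k)$ on $B_k$. Thus, for $0\le\eta\in C_c(X)$,
$$\int\eta\operatorname{lip}\Phi(F_r)\,d\mu\le C\int\sup_{B(x,Cr)}\big(\eta|\nabla\Phi(F_r)|\big)\,d\nu_F(x).$$
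At a Lebesgue point $x$ of $f$ we have $\sup_{B(x,Cr)}|F_r-F(x)|\to0$. Letting $r\to0$ gives $\|D\Phi(F)\|\le C|\nabla\Phi(F)|\nu_F$ on the Lebesgue set. On its $\mu$-null complement we get $\|D\Phi(F)\|\le C\|\nabla\Phi\|_\infty\nu$. This proves (3.3).

Apply the first bound to $\Phi(z)-a\cdot z$, for all rational $a$. It gives
$$|h_i\Phi(F)-a\cdot h_iF|\le C|\nabla\Phi(F)-a|\,\nu_F$$
on the Lebesgue set. Hence $h_i\Phi(F)=\nabla\Phi(F)\cdot h_iF$ there, and (3.4) follows. ∎

For a set $B$ write
$$D(B)=\nu(B)/\mu(B),\qquad E(B)=\mathcal E(B)/\mu(B).$$
We write $D(x,r)$ and $E(x,r)$ when $B=B(x,r)$.

A *rescaling* replaces $(d,\mu,h,f)$ by $(d/r,\ \mu/m,\ rh,\ f/(rt))$, and any Lipschitz chart $\pi$ by $\pi/r$. It preserves the structural constants, $\|h\|$, $\operatorname{Lip}\pi$ and $h\pi$. It divides $D$ and $E$ by $t$, and multiplies $\operatorname{div}h$ by $r$.

### 3.2. A Harnack inequality

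**Lemma 3.3.** *Let $B$ be a ball of radius $r\le1$, and let $B'\subset B$ be a ball with radius in $[\delta r,r]$. Then*
$$D(B)\le C_\delta\big(D(B')+E(16B)\big).$$

*Proof.* We use Moser's method. Rescale so that $r=\mu(B)=1$, and write $B_s=sB$. Take $t>D(B')+E(B_{16})$, subtract $f_{B'}$ from $f$, and put $w=(|f|^2+t^2)^{1/2}$.

For $0\le a\le1$, the planar field $V(z)=z(|z|^2+t^2)^{(a-1)/2}$ satisfies
$$|V(f)|\le w^a,\qquad(\operatorname{div}V)(f)\ge w^{a-1},\qquad|\nabla V|\le Ct^{a-1}.$$
Test $\sum_ih_i(V_i(f))$ against a cutoff, using (3.2) and (3.4). The error is at most $Ct^{a-1}\mathcal E(B_{16})\le Ct^a$, and $t\le w$. We obtain
$$\int_{B_s}w^{a-1}\,d\nu\le\frac C{s'-s}\int_{B_{s'}}w^a\,d\mu\qquad(1\le s<s'\le16).\tag{3.5}$$
For $a=0$, (3.3) now gives $\|D\log w\|(B_8)\le C$. For $0<a\le1$, (3.3) and (3.1) give
$$\|w\|_{L^{3a/2}(B_s)}\le\big(C/(s'-s)\big)^{1/a}\|w\|_{L^a(B_{s'})}.$$
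Iterate this, with geometrically decreasing gaps between the radii, until the exponent reaches 1:
$$\|w\|_{L^1(B_s)}\le\big(C/(s'-s)\big)^{3/a}\|w\|_{L^a(B_{s'})}\qquad(0<a\le\tfrac12).$$
The Bombieri–Giusti lemma ([4]; see [18, Lemma 2.2.6]) says that these inequalities and a bound on $\int_{B_4}|\log w|$ imply a bound on $\int_{B_2}w$. Apply it to $w/\exp((\log w)_{B_4})$. Then use the bound on $\|D\log w\|$, Jensen's inequality, and (3.1) on $B'$:
$$\int_{B_2}w\,d\mu\le Ce^{(\log w)_{B_4}}\le C_\delta e^{(\log w)_{B'}}\le C_\delta\,w_{B'}\le C_\delta t .$$
Finally, use (3.5) with $a=1$. ∎

## 4. Selecting a chart

Fix a system of dyadic cubes [13]. Each generation is a Borel partition of $X$ refining the previous one. A cube $R$ of side $\ell(R)$ has diameter at most $C\ell(R)$ and contains a *central ball* of radius $c\ell(R)$.

Two cubes are *$A$-close* if their sides have ratio in $[1/A,A]$ and their distance is at most $A$ times the larger side. Replacing a union of cubes by the union of all cubes $A$-close to one of them multiplies its measure by at most $C_A$. To see this, pass to maximal cubes.

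**Proposition 4.1.** *There are constants $C,L$ such that the following holds for every $T>2$. There is a sequence of rescalings, indexed by $j$, with $\|\operatorname{div}h\|_\infty\to0$. In each of them there are an $L$-Lipschitz map $\pi:X\to\mathbb R^2$, a cube $P$ with $\ell(P)=\mu(P)=\nu(P)=1$, and a finite family $\mathcal S$ of disjoint subcubes of $P$. With*
$$H=(h_i\pi_k)_{i,k},\qquad\rho(x)=\min_{S\in\mathcal S}\big(\ell(S)+d(x,S)\big),$$
*these satisfy:*

**(a)** *$\nu(\bigcup\mathcal S)\ge1/3$ and $\mu(\bigcup\mathcal S)\le1/T$.*

**(b)** *If $\rho(x)\le1$, then $D(x,16)\le C$, and $D(x,r)\le CT$ for $\rho(x)\le r\le16$.*

**(c)** *For each fixed $A$, we have $|H_R-I|+E(R)\to0$ as $j\to\infty$, uniformly over the cubes with $\ell(R)\le A$ and $\inf_R\rho\le A\ell(R)$.*

*Proof.* Put $\kappa=1/j$ and $\varepsilon=\kappa^{10j}$. Only Step 5 depends on $T$.

**Step 1: a starting cube.** There is a cube $P^0$ with $\ell(P^0)\le j^{-2}$ and
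$$\mathcal E\big(\{d(\cdot,P^0)<j\ell(P^0)\}\big)<\varepsilon^2\nu(P^0).$$
Indeed, sum both sides over the cubes of a fine generation that meet a set $Z$ from Lemma 3.1. The neighbourhoods on the left have overlap at most $C_j$, and their union shrinks to $Z$.

Rescale so that $\ell(P^0)=\mu(P^0)=\nu(P^0)=1$, and regard $(P^0,\mu)$ as a probability space. Let $R_n(x)$ be the cube containing $x$ that lies $n$ generations below $P^0$. The martingale $D(R_n)$ converges to the density of the absolutely continuous part of $\nu$, which has integral at most $\varepsilon^2$.

Call $x$ *regular* if this limit is at most $\varepsilon$ and $E(x,r)\le\varepsilon$ for all $r\le j$. By the maximal inequality, the other points have measure at most $C\varepsilon$.

Suppose that $R\subset P^0$ contains a regular point and $D(R)\ge\kappa^{3j}$. For fixed $A$ and large $j$, Lemma 3.3 gives
$$C_A^{-1}D(R)\le D(R')\le C_AD(R),\qquad E(R')\le C_A\varepsilon\tag{4.1}$$
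for every $R'$ that is $A$-close to $R$.

For $1\le m\le2j+2$, let $\tau_m$ be the first $n$ with $D(R_n)\le\kappa^m$. At regular points these times are finite, and (4.1) gives
$$D(R_{\tau_m})\approx\kappa^m,\qquad\tau_{m+1}-\tau_m\ge c\log j .\tag{4.2}$$

**Step 2: stabilization.** Let $K(R)\subset\mathbb R^2$ be the closure of
$$\{(h\psi)_R:\ \psi:X\to\mathbb R,\ \operatorname{Lip}\psi\le1\}.$$
These are uniformly bounded symmetric convex sets. Let $s_n(\xi)$ be the support function of $K(R_n)$. For each $\xi$, it is a bounded nonnegative submartingale. At an infinite stopping time we use its limit. Therefore
$$\sum_{m=2,4,\dots,2j}\mathbb E\int_{S^1}|s_{\tau_{m+2}}-s_{\tau_m}|^2\,d\xi\le C .$$
Choose $m$ for which the summand is at most $C/j$. Then choose a stopping cube $P'$ of $\tau_m$ on which both the mean of this integral and the proportion of non-regular points tend to zero.

Along a subsequence, $K(P')$ converges to a convex set $K_*$. The support functions are uniformly Lipschitz. So, in probability on $P'$, $s_{\tau_{m+2}}$ converges uniformly on $S^1$ to the support function of $K_*$.

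**Step 3: $K_*$ spans $\mathbb R^2$.** Suppose a unit vector $\xi$ is orthogonal to $K_*$. For this step, rescale so that $\ell(P')=\mu(P')=\nu(P')=1$. Put $b=\xi\cdot h$ and $g=\xi\cdot(f-f_{P'})$. Let $\eta$ be a standard Lipschitz bump in the central ball of $P'$. By (4.1) and (3.2),
$$c\le\int\eta\,d\nu=-\int g\,b\eta\,d\mu+o(1).$$
Let $g_N$ be the conditional expectation of $g$ on the cubes $N$ generations below $P'$, which have side $\ell_N$. By (3.1) and (4.1), $\int_{P'}|g-g_N|\le C\ell_N$ and $|g_N|\le C_N$. By (4.2) and the submartingale property,
$$\Big|\int g_N\,b\eta\,d\mu\Big|\le C_N\int_{P'}s_{\tau_m+N}(\xi)\le C_N\int_{P'}s_{\tau_{m+2}}(\xi)+o(1)=o(1).$$
Thus $c\le C\ell_N$ for every $N$, which is impossible.

**Step 4: the chart.** By Step 3, $K_*$ has two linearly independent extreme points $p_1,p_2$. Choose 1-Lipschitz functions $\psi_k$ with $(h\psi_k)_{P'}\to p_k$.

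Consider the martingale $(h\psi_k)_{R_n}$ on $P'$, stopped at $\tau_{m+2}$. Any limit law of its final value is supported in $K_*$ and has barycentre $p_k$. It is therefore the Dirac mass at $p_k$.

Let $\pi$ be the fixed linear transform of $(\psi_1,\psi_2)$ that takes the matrix $(p_1,p_2)$ to $I$. Call $R_n(x)$ *bad* if $x\in P'$, $\tau_m\le n\le\tau_{m+2}(x)$ and $|H_{R_n(x)}-I|>\delta_j$. If $\delta_j\to0$ slowly enough, Doob's inequality shows that the bad cubes cover $o(\mu(P'))$.

Let $\mathcal G$ be the set of regular points of $P'$ that lie in no cube $A_j$-close to a bad cube. If $A_j\to\infty$ slowly enough, then $\mu(P'\setminus\mathcal G)=o(\mu(P'))$. We can therefore choose a stopping cube $P$ of $\tau_{m+1}$ that meets the concentric half of the central ball of $P'$ and satisfies $\mu(P\setminus\mathcal G)=o(\mu(P))$. By (4.2), $\ell(P)/\ell(P')\to0$ and $D(P)\approx\kappa^{m+1}$.

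Suppose that $R\subset P$ meets $\mathcal G$, and that $D\ge D(P)/2$ on all cubes from $R$ up to $P$. Let $R'$ be $A$-close to $R$. For large $j$ we have $R'\subset P'$. Every cube between $R'$ and $P'$ is $C_A$-close to a cube between $R$ and $P'$. By (4.1), it has density at least $c_A\kappa^{m+1}>\kappa^{m+2}$. Thus $R'$ precedes $\tau_{m+2}$. It is not bad, because $R$ meets $\mathcal G$. Hence
$$|H_{R'}-I|\le\delta_j,\qquad E(R')=o(D(P)).\tag{4.3}$$

**Step 5: the family $\mathcal S$.** Rescale so that $\ell(P)=\mu(P)=\nu(P)=1$. Starting from $P$, stop when $D$ first leaves $(1/2,T)$.

The stopping cubes with $D\le1/2$ have total $\nu$-measure at most $1/2$. On the set that never stops, $\nu$ is absolutely continuous, so this set has $\nu$-measure at most $\mathcal E(P)=o(1)$.

The remaining stopping cubes satisfy $T\le D\le CT$, by doubling. Those missing $\mathcal G$ have total $\nu$-measure at most $CT\mu(P\setminus\mathcal G)=o(1)$. So finitely many of those meeting $\mathcal G$ form a family $\mathcal S$ satisfying (a).

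Every cube in (c) is $C_A$-close to a cube $R$ with $S\subset R\subset P$ for some $S\in\mathcal S$. So (4.3) gives (c). Such cubes $R$ have $D(R)\le CT$, and $D(P)=1$. So (4.1) gives (b). ∎

From now on we work with this sequence. **Unsubscripted constants are independent of $T$, $A$ and $j$.** The symbol $o(1)$ refers to $j\to\infty$ with all other parameters fixed. The function $\rho$ is 1-Lipschitz and has a positive minimum. Put $U=\{\rho<1/2\}$, so that $\mu(U)\le C$.

### Weak norms

For $B=B(x,r)$, a *test function* is a $1/r$-Lipschitz function $\phi$ with $|\phi|\le1$ that vanishes outside $B$. Define
$$[F]_B=\sup_\phi\frac{|\int\phi F\,d\mu|}{\mu(B)} .$$
Let $\alpha_F(B)=\alpha_F(x,r)$ be the same supremum over test functions of mean zero. Put $\eta_B=(1-d(x,\cdot)/r)_+$ and
$$\langle F\rangle_B=\frac{\int\eta_BF\,d\mu}{\int\eta_B\,d\mu}.$$
We use the same notation with a measure in place of $F\mu$. For $r\le1$,
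$$[F-\langle F\rangle_B]_B\le C\alpha_F(B),\qquad|\langle hg\rangle_B|\le Cr^{-1}\operatorname{avg}_B|g| .\tag{4.4}$$
The first inequality follows by subtracting a multiple of $\eta_B$ from $\phi$. The second follows from (3.2).

With $r_n=2^{-n}$, we have the usual square function estimate
$$\sum_{n\ge0}\int\alpha_F(x,r_n)^2\,d\mu(x)\le C\int|F|^2\,d\mu .\tag{4.5}$$
Indeed, mean-zero test functions for balls $B,B'$ of radii $r\ge r'$ satisfy $|\int\phi\phi'|\le(r'/r)\mu(B')$, and they are orthogonal if the balls are disjoint. For balls centred on nets, Schur's test with weights $\mu(B)^{1/2}$ bounds the Gram matrix of the functions $\phi/\mu(B)^{1/2}$. This gives (4.5).

**Lemma 4.2.** *Fix $A$. Then $[H-I]_B+E(B)=o(1)$, uniformly over the balls $B=B(x,r)$ with $\rho(x)/A\le r\le A$. Moreover,*
$$\sum_{n\ge0}\int_{U\cap\{\rho\le Ar_n\}}\alpha_H(x,r_n)^2\,d\mu=o(1).\tag{4.6}$$

*Proof.* Decompose into cubes of side $\approx\delta r$ and use (c). This gives $E(B)=o(1)$ and $[H-I]_B\le C\delta+o(1)$ for every $\delta>0$.

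For (4.6), take the maximal cubes with $\ell(R)\le\delta\inf_R\rho$. Let $F=\sum(H_R-I)1_R$, where the sum runs over those meeting $\{\rho<2\}$. By (c), $\|F\|_2=o(1)$. If $\delta\le c/A$, then on the domain of integration
$$\alpha_H(x,r_n)\le\alpha_F(x,r_n)+C\delta\operatorname{avg}_{B(x,2r_n)}(\rho/r_n).$$
By (4.5) and Fubini's theorem, the sum in (4.6) is at most
$$o(1)+C\delta^2\int_{\{\rho<3\}}\ \sum_{n:\ \rho\le(A+2)r_n}(\rho/r_n)^2\,d\mu\le o(1)+C_A\delta^2 .$$
Let $\delta\to0$. ∎

## 5. Two consequences of $Q<3$

### 5.1. The density stays bounded for many further scales

**Lemma 5.1.** *Fix $A$. For large $j$ and every $x$ with $\rho(x)\le1$,*
$$D(x,r)\le CT\quad\text{if }\rho(x)/A\le r\le1,\qquad\quad D(x,r)\le C\quad\text{if }1/A\le r\le1 .$$

The point is that $C$ does not depend on $A$.

*Proof.* Rescale the ball of radius $\rho(x)$, or of radius 1, using (b) and Lemma 4.2. It suffices to prove the following claim, and we may pass to subsequences.

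*Claim.* Let $B_s=B(x_j,s)$. Suppose that $\mu(B_1)=1$, $D(B_{16})\le1$, and
$$E(B_{16})+[H-I]_{B_{16}}+\|\operatorname{div}h\|_\infty\to0 .$$
If $0\le\eta\le1$ are uniformly Lipschitz functions vanishing outside $B_2$, then $\int\eta\,d\nu\le C\int\eta\,d\mu+o(1)$, with $C$ independent of $\eta$.

Normalize $f_{B_{16}}=0$ and $\pi(x_j)=0$. Write $\pi=(p,q)$ and $d=d(x_j,\cdot)$.

**Step 1: $f$ is asymptotically bounded.** Let $\Psi\ge0$ be $C^1$ with $0\le\Psi'\le1$. Testing $h_1\Psi(u)$ against a cutoff and using Lemma 3.2 gives
$$\|D\Psi(u)\|(B_s)+\int_{B_s}\Psi'(u)\,d\nu\le\frac C{s'-s}\int_{B_{s'}}\Psi(u)\,d\mu+o(1)\tag{5.1}$$
for $1\le s<s'\le16$, uniformly in $\Psi$. Put $Y(k,s)=\limsup_j\int_{B_s}(u-k)_+\,d\mu$. Then (5.1), (3.1) and Hölder's inequality give
$$Y(k',s)\le\frac{C\,Y(k,s')^{4/3}}{(s'-s)(k'-k)^{1/3}}\qquad(k'>k\ge0).$$
Since $Y(0,16)\le C$, De Giorgi's iteration yields $Y(k_0,8)=0$ for a constant $k_0$. Apply (5.1) once more, and argue likewise for $-u$ and $\pm v$. We obtain a constant $k$ with
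$$(\mu+\nu)(B_7\cap\{|f|>k\})\to0 .\tag{5.2}$$

**Step 2: two planar currents.** Let $\bar u$ be a smooth truncation of $u$, with $|\bar u|\le2k$ and $\bar u=u$ where $|u|\le k$. Let $\vartheta$ be smooth and convex, with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta'=1$ on $[1,\infty)$. Put
$$\Theta=\vartheta(4-d+\bar u/k),\qquad\Gamma=\vartheta'(4-d+\bar u/k).$$
Both vanish outside $B_6$, and $\Gamma\ge\eta$ where $|u|\le k$. For $\gamma\in\{\Gamma,\eta\}$, take the weak limits
$$m^\gamma=\lim(q,v)_\#(\gamma\mu),\qquad n^\gamma=\lim(q,v)_\#(\gamma\nu),\qquad M=\lim(p,q,v)_\#(\Gamma\mu).$$
By (5.2), these measures are compactly supported and no mass is lost. Also $m^\eta\le m^\Gamma$ and $n^\eta\le n^\Gamma$.

We now integrate (3.4) over $X$, for compactly supported functions. By (3.2), the total integral of $h_i$ of each such function is $o(1)$. We may also replace $H$ by $I$ at cost $o(1)$. Indeed, its coefficients are Lipschitz functions of $(d,\pi,\eta,f)$, and $f$ is within $Cr$ in $L^1(B_7)$ of its $C_r$-Lipschitz discrete convolution.

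Let $\Phi$ be smooth and compactly supported. Integrating $h_1(\Theta\,\Phi(q,v))$ gives
$$\frac1k\int\Gamma\,\Phi(q,v)\,d\nu=\int\Gamma\,\Phi(q,v)\,(h_1d)\,d\mu+o(1).$$
Hence
$$n^\Gamma\le Cm^\Gamma .\tag{5.3}$$
Integrating $h_2(\gamma\,\Phi(q,v))$ gives
$$\Big|\int\partial_1\Phi\,dm^\gamma+\int\partial_2\Phi\,dn^\gamma\Big|\le C_\gamma\|\Phi\|_\infty .$$
So the divergence of $(m^\gamma,n^\gamma)$ is a measure. In the same way, integrating $h_1(\Gamma\,\Phi(p,q,v))$ shows that $\partial_1M$ is a measure.

**Step 3: $m^\Gamma$ is singular.** Cover $B_6$ by at most $C\delta^{-Q}$ balls $B^i$ of radius $\delta$, with bounded overlap. By (3.1),
$$\sum_i\int_{B^i}|v-v_{B^i}|\,d\mu\le C\delta .$$
Thus, outside a set of measure $C/t$, the map $(p,q,v)$ takes values in $C\delta^{-Q}$ closed boxes of size $C\delta\times C\delta\times2t\delta$. The same covering property holds for the limit $M$. Take $t=\delta^{(Q-3)/2}$ and let $\delta\to0$. Since $Q<3$, we get $M\perp\mathcal L^3$.

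Integrating $\partial_1M$ in the first variable shows that $M\ll\mathcal L^1\otimes\sigma$, where $\sigma$ is the projection of $|\partial_1M|$ to the last two variables. Since $M$ is singular, in fact $M\ll\mathcal L^1\otimes\sigma^s$. Its projection $m^\Gamma$ is therefore singular.

**Step 4.** We use the planar rank-one theorem in the following form [8, Corollary 1.12]. If the divergences of two $\mathbb R^2$-valued measures on $\mathbb R^2$ are measures, then their densities with respect to any singular measure are almost everywhere linearly dependent.

Both $(m^\Gamma,n^\Gamma)$ and $(m^\eta,n^\eta)$ are absolutely continuous with respect to the singular measure $m^\Gamma$. So their densities are parallel, and (5.3) gives $n^\eta\le Cm^\eta$. Comparing total masses proves the claim. ∎

### 5.2. Cutoffs that are smooth in the chart

A *$\pi$-smooth function* is a function given locally as $\Phi\circ\pi$ with $\Phi$ smooth. We require that, at each point $x$ of an overlap, the two functions $\Phi$ have the same germ at $\pi(x)$. These germs are part of the data.

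The derivatives $\partial_ig=(\partial_i\Phi)\circ\pi$ are then well defined and $\pi$-smooth. They commute and obey the usual rules of calculus. Writing $\nabla=(\partial_1,\partial_2)$, we have
$$hg=H\nabla g,\qquad\operatorname{lip}g\le L|\nabla g| .$$

**Lemma 5.2.** *There is a constant $\Lambda$, a power of 2, with the following property. Fix $A$. For large $j$ and $\rho(x)/A\le r\le1$, there is a $\pi$-smooth $\chi$ with*
$$0\le\chi\le1,\qquad\chi=1\text{ on }B(x,r),\qquad\chi=0\text{ off }B(x,\Lambda r),\qquad|\nabla^k\chi|\le C_kr^{-k}.$$

*Proof.* Rescale so that $\Lambda r=1$ and $\mu(B(x,1))=1$. Let $O$ be the connected component of $\pi^{-1}(B(\pi(x),3Lr))$ containing $x$. It is open and contains $B(x,r)$.

It suffices to show that $O\subset B(x,1)$. Indeed, take a planar bump equal to 1 on $B(\pi(x),\frac32Lr)$ and supported in $B(\pi(x),2Lr)$. Compose it with $\pi$ on $O$, and extend by zero. The result is $\pi$-smooth because $|\pi-\pi(x)|=3Lr$ on $\partial O$.

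Let $0\le\zeta\le1$ be smooth, equal to 1 on $B(\pi(x),4Lr)$ and supported in $B(\pi(x),5Lr)$. Let $\vartheta$ be smooth and nonincreasing, equal to 1 on $(-\infty,2]$ and to 0 on $[3,\infty)$. Write $d=d(x,\cdot)$, and fix $C_1\ge\|hd\|_\infty$.

For $|e|\le1$ and $0\le t\le1$, put $F_t=\zeta(\pi-te)\,\vartheta(d-C_1t)$. We have $\int(e\cdot h)F_t\,d\mu=o(1)$. Together with Lemma 4.2, this gives
$$\frac d{dt}\int F_t\,d\mu=\int\zeta(\pi-te)\,|\vartheta'(d-C_1t)|\,(C_1-e\cdot hd)\,d\mu+o(1)\ge-o(1),$$
uniformly in $t$ and $e$. Integrate in $t$ and average over $e$ in the unit disc. The result is
$$\int_{B(x,2)}\zeta(\pi)\,d\mu\le Cr^2+o(1).$$

If the connected set $O$ leaves $B(x,1)$, it contains at least $c/r$ points of $B(x,1)$ that are $2r$-separated. The balls of radius $r$ about these points have measure at least $cr^Q$, and $\zeta(\pi)=1$ on them. Thus $cr^{Q-1}\le Cr^2+o(1)$. Since $Q<3$, this is false when $r=1/\Lambda$ is a small enough constant. ∎

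Let $B$ be a ball of radius $r\le1$ as in Lemma 4.2. If $g$ is $\pi$-smooth, vanishes outside $B$, and satisfies $|\nabla^kg|\le r^{1-k}$ for $0\le k\le2$, then
$$\Big|\int\nabla g\,d\mu\Big|\le C\big(\alpha_H(B)+r\|\operatorname{div}h\|_\infty\big)\mu(B).\tag{5.4}$$
This follows from (4.4), from $\langle H\rangle_B=I+o(1)$, and from the identity
$$\langle H\rangle_B\int\nabla g=\int hg-\int(H-\langle H\rangle_B)\nabla g .$$

## 6. A square function estimate for affine approximation

Given $T$, fix
$$J=\lceil T^2\rceil,\qquad A=100\Lambda2^J .$$
Let $n_0$ be the least integer with $\Lambda r_{n_0}\le10^{-3}$.

Let $w$ be the discrete convolution of $f$ at the variable scale $\delta\rho$, where $\delta=c/(AT)$. That is, use balls $B(x_i,\delta\rho(x_i))$ of bounded overlap and a subordinate Lipschitz partition of unity. By (3.1) and Lemma 5.1, for large $j$ the map $w$ is locally $CT$-Lipschitz on $U$, and
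$$\operatorname{avg}_{B(x,r)}|w-f|\le r\qquad\text{if }B(x,r)\subset U\text{ and }\rho(x)\le Ar .\tag{6.1}$$

All pairs $(x,n)$ used below satisfy $n\ge n_0$, $\rho(x)<1/3$ and $\rho(x)\le A'r_n$, for some $A'$ independent of $j$. So Lemmas 4.2 and 5.2 apply to all the balls that occur, once $j$ is large.

Define
$$\beta_n(x)=r_n^{-1}\min_\ell\operatorname{avg}_{B(x,4\Lambda r_n)}|w-\ell\circ\pi|,$$
where $\ell$ ranges over affine maps of $\mathbb R^2$. Let $\ell_{n,x}$ be a minimizer, and put $a_n(x)=\nabla\ell_{n,x}$.

On a ball $B$ of radius $r$ we have $\langle h(\ell\circ\pi)\rangle_B=\langle H\rangle_B\nabla\ell$. So (4.4) gives
$$r|\nabla\ell|\le C\operatorname{avg}_B|\ell\circ\pi| .\tag{6.2}$$
In particular, minimizers exist and $\beta_n+|a_n|\le CT$. Also by (4.4),
$$|\langle H\rangle_B\,a_n(x)-\langle hw\rangle_B|\le C\beta_n(x),\qquad B=B(x,r_n).\tag{6.3}$$

For each $n$, take a maximal $r_n$-separated set $\{x_i\}$. At its points in the region under consideration, take the cutoffs $\chi_i$ of Lemma 5.2 with $r=r_n$. Let $\ell_i\circ\pi$ be a best affine approximation of $w$ in $L^1(B(x_i,r_n))$. Define the $\pi$-smooth functions
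$$\tilde\chi_i=\frac{\chi_i}{\sum_k\chi_k},\qquad g_n=\sum_i\tilde\chi_i\,(\ell_i\circ\pi).$$
Applying (6.2) to $\ell_i-\ell_{n,x}$, we obtain
$$|\nabla^k(g_m-\ell_{n,x}\circ\pi)|\le Cr_n^{1-k}\beta_n(x)\quad\text{on }B(x,2\Lambda r_n),\tag{6.4}$$
for $m\in\{n,n+1\}$ and $0\le k\le3$.

**Proposition 6.1.** *For large $j$,*
$$\sum_{n\ge n_0}\int_{\{\rho\le\min(Ar_n,\,1/4)\}}\beta_n^2\,d\mu\le CT^2 .$$

*Proof.* Divide $w$ by $T$, so that it is locally $C$-Lipschitz. Let $N$ be a large constant, to be chosen. For $B=B(x,4\Lambda r_m)$, we claim that
$$\beta_m(x)^2\le\frac C{N^2}\sum_{n=m+1}^{m+N}\operatorname{avg}_{4B}\beta_n^2+C_N\big(\alpha_{hw}(8B)^2+\alpha_H(8B)^2\big).\tag{6.5}$$
The idea is that the gradients of the $g_n$ are almost orthogonal once their common mean is removed.

Subtract from $w$, and from all its approximants, the linear function of $\pi$ with gradient $\langle H\rangle_{8B}^{-1}\langle hw\rangle_{8B}$. This gradient is bounded, and the numbers $\beta_n$ do not change. Put $\omega=[hw]_{8B}$ for the new $w$. By (4.4), $\omega$ is at most $C(\alpha_{hw}(8B)+\alpha_H(8B))$, computed with the old $w$.

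Let $m<n\le m+N$ and $z\in4B$. By (6.3), $|a_n(z)|\le Cb_n(z)$, where $b_n=\beta_n+C_N\omega$. So (6.4) gives
$$\sup_{B(z,r_n)}\big(|\nabla g_n|+r_n|\nabla^2g_n|\big)+r_n^{-1}\operatorname{avg}_{B(z,r_n)}|w-g_n|\le Cb_n(z).\tag{6.6}$$
Write $\|b_n\|^2=\operatorname{avg}_{4B}b_n^2$ and $\Sigma^2=\sum_{n=m+1}^{m+N}\|b_n\|^2$. Averaging (6.6) over $z$ also shows that $|\nabla g_n|+r_m|\nabla^2g_n|\le C_N\Sigma$ on $2B$.

Let $\eta$ be a standard cutoff between $B$ and $2B$. For $m<l<n\le m+N$, put $\phi=\eta\nabla g_l$. Then
$$\int\phi\cdot\nabla g_n=\int\phi\cdot(I-H)\nabla g_n+\int\phi\cdot h(g_n-w)+\int\phi\cdot hw .$$
After division by $\mu(B)$, the three terms are bounded as follows.

- The first is at most $C_N[H-I]_{8B}\Sigma^2=o(1)\Sigma^2$.
- For the second, integrate by parts and use (6.6) on balls of radius $r_n$. This gives the bound $C2^{l-n}\|b_l\|\,\|b_n\|$.
- The third is at most $C_N\omega\Sigma$, by the definition of $\omega$.

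The diagonal terms satisfy $\int\eta|\nabla g_n|^2\le C\|b_n\|^2\mu(B)$. Hence, for large $j$, the mean $\bar g=N^{-1}\sum_{n=m+1}^{m+N}g_n$ satisfies
$$\operatorname{avg}_B|\nabla\bar g|^2\le CN^{-2}\Sigma^2+C_N\omega^2 .$$
By (6.6), also $\operatorname{avg}_B|w-\bar g|\le Cr_m\Sigma/N$. The Poincaré inequality for $\bar g$, with $\operatorname{lip}\bar g\le L|\nabla\bar g|$, now gives (6.5).

To sum (6.5), use the 2-Lipschitz function $\sigma=\rho/A+(\rho-1/4)_+$, and put
$$\mathfrak S=\sum_{n\ge n_0}\int_{\{\sigma\le r_n\}}\beta_n^2\,d\mu .$$
This sum dominates the one in the statement. It is finite because $\min\rho>0$.

Integrate (6.5) over $\{\sigma\le r_m\}$ and sum over $m\ge n_0$. Each $n$ occurs for at most $N$ values of $m$, and the pairs $(z,n)$ on the right satisfy $z\in U$ and $\sigma(z)\le C2^Nr_n$. For each $z$, at most $N+C$ of these values of $n$ fail the condition $\sigma(z)\le r_n$. Use $\beta_n\le C$ for these, and apply (4.5) to $1_Uhw$ and $1_UH$. We get
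$$\mathfrak S\le\frac CN(\mathfrak S+N)+C_N .$$
Choose $N\ge2C$. ∎

## 7. Proof of Theorem A

Let $V=\{\rho<8\Lambda r_{n_0}\}$. For $x\in V$, let $n(x)$ be the largest $n$ with $\rho(x)<8\Lambda r_n$. By Proposition 6.1 and the choice of $J$, there is $s\in\{1,\dots,J\}$ with
$$\int_V\beta_{n(x)+s}(x)^2\,d\mu\le C .\tag{7.1}$$
Define the smoothed density
$$\lambda(x)=\langle\nu\rangle_{B(x,r_{n(x)+s})},\qquad x\in V .$$
We shall show that, for large $T$ and then large $j$,
$$cT\le\int_V\lambda^2\,d\mu\le C .\tag{7.2}$$
Since $c$ and $C$ do not depend on $T$, this is the desired contradiction.

**Step 1: the lower bound.** Let $V'=\bigcup_{S\in\mathcal S}\{d(\cdot,S)<\ell(S)\}$. By (a) and doubling, $\mu(V')\le C/T$. By (a) and (1.1), $\ell(S)\le CT^{-1/3}$ for each $S$. So $V'\subset V$ when $T$ is large.

For $y\in\bigcup\mathcal S$, the ball $B_y=B(y,2^{-s}\rho(y)/(32\Lambda))$ lies in $V'$. If $x\in B_y$ and $B=B(x,r_{n(x)+s})$, then $\eta_B(y)\ge1/2$ and $\mu(B)\le C\mu(B_y)$. Fubini's theorem and (a) give
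$$\int_{V'}\lambda\,d\mu\ge c\,\nu\Big(\bigcup\mathcal S\Big)\ge c/3 .$$
The Cauchy–Schwarz inequality now gives the lower bound in (7.2).

**Step 2: an almost conformal map with compact support.** For $n\ge n_0$, let $\theta_n=1-\prod_i(1-\chi_i)$. The product runs over the net points of scale $r_n$ with $\rho(x_i)\le5\Lambda r_n$. Then
$$\theta_n=1\text{ on }\{\rho\le4\Lambda r_n\},\qquad\theta_n=0\text{ on }\{\rho\ge6\Lambda r_n\},\qquad|\nabla^k\theta_n|\le C_kr_n^{-k}.$$
Put
$$G_n=\theta_n\,(g_{n+s+1}-g_{n+s}),\qquad G=\sum_{n\ge n_0}G_n .$$
The sum is finite, and $G$ is $\pi$-smooth and supported in $V$. Near $x\in V$, with $n=n(x)$, the sum telescopes:
$$G=g_{n+s}-g_{n_0+s}+G_n .$$

The second bound of Lemma 5.1, together with (3.1), (6.1) and (6.2), gives $\beta_{n_0+s}+|a_{n_0+s}|\le C$ on $V$. Hence $|\nabla g_{n_0+s}|\le C$ there.

For $B=B(x,r_{n+s})$, (4.4), (6.1) and Lemma 4.2 give
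$$\langle hw\rangle_B=\langle hf\rangle_B+O(1)=\lambda(x)I+O(1).$$
By (6.3) and (6.4), it follows that
$$|\nabla G(x)-\lambda(x)I|\le C\big(1+\beta_{n(x)+s}(x)\big).$$
Since $\det(\lambda I+M)\ge\frac12\lambda^2-C|M|^2$ for $2\times2$ matrices, (7.1) yields
$$\int_V\lambda^2\,d\mu\le C+2\int\det\nabla G\,d\mu .\tag{7.3}$$

**Step 3: the Jacobian has integral $o(1)$.** For scalar $\pi$-smooth functions $\phi,\psi$, write
$$\{\phi,\psi\}=\partial_1\phi\,\partial_2\psi-\partial_2\phi\,\partial_1\psi=\partial_2(\psi\,\partial_1\phi)-\partial_1(\psi\,\partial_2\phi).$$
Let $F_n=\sum_{m<n}G_m$, and denote components by superscripts. Then
$$\det\nabla G=\sum_n\big(\{F_{n+1}^1,G_n^2\}-\{F_n^2,G_n^1\}\big).$$

Fix $n$ and put $r=r_{n+s}$. Near the support of $G_n$ we have $F_n=g_{n+s}-g_{n_0+s}$. So (6.4) gives there
$$|\nabla^kF_n|+|\nabla^kF_{n+1}|\le CTr^{1-k}\qquad(1\le k\le3).$$
Split $G_n=\sum_i\tilde\chi_iG_n$, using the partition of unity of scale $r$. The $n$-th summand becomes a sum of first derivatives of functions
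$$g=\tilde\chi_i\,G_n^a\,\partial_lF^b,\qquad F\in\{F_n,F_{n+1}\},$$
with four such functions for each $i$. Each $g$ vanishes outside $B(x_i,\Lambda r)$. By (6.4), for every $z\in B(x_i,r)$,
$$|\nabla^kg|\le CT\beta_{n+s}(z)\,r^{1-k}\qquad(0\le k\le2).$$
Apply (5.4), average over $z$, and sum over $i$ and $n$. We obtain
$$\Big|\int\det\nabla G\,d\mu\Big|\le CT\sum_{n\ge n_0}\int_{\{\rho\le8\Lambda r_n\}}\beta_{n+s}(z)\Big(\alpha_H(z,2\Lambda r_{n+s})+r_{n+s}\|\operatorname{div}h\|_\infty\Big)\,d\mu(z).$$
By the Cauchy–Schwarz inequality, Proposition 6.1 and (4.6), the right side is at most $CT^2\cdot o(1)$. It tends to zero as $j\to\infty$ with $T$ fixed.

With (7.3), this proves the upper bound in (7.2), and Theorem A follows. ∎
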